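\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Observation}[Theorem]{Observation}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\bP}{\mathbf{P}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PO}{\mathbb{P}(\Omega_{\mathbf{P}})}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\HH}{\mathsf{H}^0}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Nets, pencils, and a short proof of\\ the General Debarre Ampleness Conjecture}
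\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bP$ be a smooth projective variety of dimension $N$ over an algebraically closed field of any characteristic, and let $\cL_1,\dots,\cL_c$ be $c\geqslant N/2$ ample line bundles on it. We give a short proof that generic hypersurfaces $H_i\in|\cL_i^{d_i}|$ of large degrees $d_i$ meet in a variety with ample cotangent bundle. Xie proved this for almost proportional line bundles. We do not need that hypothesis, so his General Debarre Ampleness Conjecture follows.

First, we write down a hypersurface that forces a prescribed net to have small degree on every curve that could obstruct ampleness. Next, we show that $c$ suitable nets cannot all have small degree on one curve. The proof is effective: when all the $\cL_i$ equal one very ample line bundle, degrees $d_i\geqslant 12\,N^{N+3}$ suffice.
\end{abstract}

\maketitle

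\section{\bf Introduction}

Ampleness of the cotangent bundle is a strong form of hyperbolicity. A complex projective manifold with this property has no entire curves, and if it is defined over a number field, Lang's conjecture predicts that it has finitely many rational points. Debarre~\cite{Debarre} proposed a large supply of examples: generic complete intersections of high multidegree in $\PP^N$ of codimension at least $N/2$. No smaller codimension is possible~\cite{Schneider}. Debarre's conjecture was settled by Xie~\cite{Xie18}, and independently, with a non-uniform degree bound, by Brotbek and Darondeau~\cite{BD}.

\begin{Theorem}[\cite{Xie18}]
If $c\geqslant N/2$ and $d_1,\dots,d_c\geqslant N^{N^2}$, then a generic complete intersection of multidegree $(d_1,\dots,d_c)$ in $\PP^N_{\mathbb C}$ has ample cotangent bundle.
\end{Theorem}

Up to a uniform degree bound, both approaches go through four stages.
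\begin{itemize}
\item[\bf (1)] Negatively twisted symmetric differential forms are constructed, either as determinants or as pullbacks from a universal family over a product of Grassmannians.
\item[\bf (2)] Their base locus is controlled, either by the moving coefficients method and its Core Lemma or by Nakamaye's theorem.
\item[\bf (3)] The argument is repeated on every intersection of coordinate hyperplanes.
\item[\bf (4)] Xie's product coup passes from special degrees to all large degrees.
\end{itemize}

Deng~\cite{Deng} made the approach of~\cite{BD} effective in characteristic zero. His bounds are $(2N)^{N+3}$ for equal degrees and $16c^2(2N)^{2N+2c}$ for arbitrary degrees (for the latter, see the introduction of~\cite{BD}). A recent account of the subject is~\cite[\S2.3]{Diverio}.

Brotbek and Darondeau point out that their proof does not allow the hypersurfaces to come from powers of different line bundles. In~\cite{Xie16}, Xie formulated the expected statement over an algebraically closed field $\KK$ of any characteristic, which is also our setting.

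\medskip\noindent
{\bf General Debarre Ampleness Conjecture.}
Let $\cL_1,\dots,\cL_c$ be very ample line bundles on a smooth projective $\KK$-variety of dimension $N\leqslant 2c$. If $d_1,\dots,d_c$ are all large enough, then generic hypersurfaces $H_i\in|\cL_i^{d_i}|$ meet in a variety with ample cotangent bundle.
\medskip

Xie proved the case $\cL_1=\dots=\cL_c$ with the bound $N^{N^2}$~\cite[Theorem~1.2 and \S6.8]{Xie16}. We recover it in the following form.

\begin{Theorem}\label{thm:one}
Let $\cL$ be a very ample line bundle on a smooth projective $\KK$-variety $\bP$ of dimension $N\geqslant1$, and let $c,r\geqslant0$ satisfy $2c+r\geqslant N$. Suppose that:
\[
d_1,\dots,d_{c+r}\ \geqslant\ \min\big\{12\,N^{N+3},\ N^{N^2}\big\}.
\]
For generic hypersurfaces $H_i\in|\cL^{d_i}|$, put $V:=H_1\cap\dots\cap H_c$ and $X:=H_1\cap\dots\cap H_{c+r}$. Then $\Omega_V|_X$ is ample.
\end{Theorem}

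The main result of~\cite{Xie16}, its Theorem~1.4, treats ample line bundles $\cL_i$ that are {\sl almost proportional} to one very ample $\cL$. This means that a positive multiple of each class $[\cL_i]$ lies strictly between $[\cL]$ and $(1+\epsilon_0)[\cL]$ in the order given by the ample cone, where $\epsilon_0=3/(N^{N^2/2}-1)$. We prove the same statement with this hypothesis deleted.

\begin{Theorem}\label{thm:main}
Let $\bP$ be a smooth projective $\KK$-variety of dimension $N\geqslant1$, let $c,r\geqslant0$ satisfy $2c+r\geqslant N$, and let $\cL_1,\dots,\cL_{c+r}$ be any ample line bundles on $\bP$. There is an integer $\mathtt d$ with the following property. For all $d_1,\dots,d_{c+r}\geqslant\mathtt d$ and generic hypersurfaces $H_i\in|\cL_i^{d_i}|$, the cotangent bundle of $V:=H_1\cap\dots\cap H_c$ has ample restriction to $X:=H_1\cap\dots\cap H_{c+r}$.
\end{Theorem}

The case $r=0$ contains the General Debarre Ampleness Conjecture, which to our knowledge was open. The integer $\mathtt d$ is explicit; see~\eqref{eq:d} and Proposition~\ref{prop:mu}.

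In place of the stages {\bf (1)}--{\bf (4)}, our proof uses the rational root test on a curve and two dimension counts. Section~\ref{sec:strategy} reduces the problem to an inequality on curves. Sections~\ref{sec:hypersurface} and~\ref{sec:nets} prove two estimates, which are combined in Section~\ref{sec:applications} to give both theorems. The dimension counts are carried out in Section~\ref{sec:details}.

\section{\bf Overall Strategy}\label{sec:strategy}

Brotbek~\cite{Brotbek14} proved Debarre's conjecture for surfaces by means of Morse inequalities. Coskun and Riedl~\cite{CR} pushed that method to codimension $c\geqslant 2\dim X-2$, with polynomial degree bounds. The proofs that reach $c=\dim X$ descend instead from Brotbek's work~\cite{Brotbek16} on Fermat-type equations whose coefficients have low degree. They construct one example and then use the openness of ampleness.

We keep this plan and borrow two further ideas. The first, from~\cite{Brotbek16,Xie18,Xie16} and, in the study of hyperbolic surfaces, from Nadel~\cite{Nadel}, is that high powers survive differentiation and can be divided out. The second, from~\cite{BD}, is to read an equation and its differential as polynomials in those high powers, with enough coefficients to rule out degeneracies by a dimension count.

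In~\cite{Xie18,Xie16,BD}, all the equations are built from one system of $N+1$ coordinates and are studied simultaneously. This ties the line bundles and the degrees to one another. Here each hypersurface is built from two or three sections of its own and is studied alone, through a polynomial in one variable.

\medskip
Let $\pi\colon\PO\to\bP$ be the bundle of tangent directions $(p,[\xi])$. It has dimension $2N-1$, and $1$-forms on $\bP$ are sections of its Serre line bundle $\cO(1)$. A {\sl curve in} a scheme $Y$ is a morphism, possibly constant, from a smooth connected projective curve $C$ to $Y$. We write $\deg_C$ for the degree of the pullback of a line bundle to $C$. A curve in $\PO$ is also a curve in $\bP$, through $\pi$, and we put:
\[
\tau_C:=\deg_C\cO(1).
\]
If $\cM$ is very ample, then $\Omega_{\bP}\otimes\cM^2$ is globally generated, because $\Omega_{\PP^m}(2)$ is. Hence:
\begin{equation}\label{eq:gg}
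\tau_C+2\deg_C\cM\ \geqslant\ 0.
\end{equation}

Sections $F_1,\dots,F_{c+r}$ of line bundles on $\bP$ define a closed subscheme:
\[
Z:=\big\{F_1=\dots=F_{c+r}=0,\ \ \dd F_1=\dots=\dd F_c=0\big\}\ \subset\ \PO.
\]
Here $\dd F_i$ is computed in any local trivialization; by Leibniz's rule, $Z$ does not depend on the choice.

\begin{Observation}\label{obs:criterion}
Let $\cH$ be an ample line bundle and $\cS_1,\dots,\cS_{c+r}$ very ample line bundles on $\bP$. Suppose that, for one choice of sections $F_i\in\HH(\bP,\cS_i)$, every curve in $Z$ satisfies:
\begin{equation}\label{eq:goal}
\tau_C\ \geqslant\ \deg_C\cH.
\end{equation}
Then $\Omega_V|_X$ is ample for generic hypersurfaces $H_i\in|\cS_i|$.
\end{Observation}

\begin{proof}
By hypothesis, $\cO(1)\otimes\pi^*\cH^{-1}$ is nef on $Z$. For large $k$, the bundle $\cO(1)\otimes\pi^*\cH^k$ is ample. The tensor product of a nef and an ample line bundle is ample~\cite{Kleiman}, so $\cO(k+1)$ is ample on $Z$.

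As the $F_i$ vary, the schemes $Z$ form a proper family. In any proper family, flat or not, a line bundle that is ample on one fibre is ample on all fibres over a Zariski neighbourhood~\cite[4.7.1]{EGA}. So $\cO(1)$ is ample on $Z$ for generic $F_i$. For such $F_i$, both $V$ and $X$ are smooth by Bertini's theorem, and $Z=\PP(\Omega_V|_X)$.
\end{proof}

In particular, the example that we construct does not have to be smooth.

\section{\bf One Hypersurface Bounds One Net}\label{sec:hypersurface}

We measure a linear system on a curve by the degree of its moving part.

\begin{Definition}
Let $u_0,\dots,u_m$ be sections of a line bundle $\cM$ on $\bP$. Their {\sl height} on a curve $C$ in $\bP$ is:
\[
h_C(u_0,\dots,u_m):=\deg_C\cM-\deg\,\min(\dv u_0,\dots,\dv u_m).
\]
The divisors are taken on $C$, and sections that vanish identically on $C$ are omitted. If all of them vanish identically, the height is $0$.
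\end{Definition}

When some $u_j$ is nonzero on $C$, the height is the degree of the pullback of $\cO_{\PP^m}(1)$ by the morphism $C\to\PP^m$ extending $[u_0:\dots:u_m]$. In particular, $h_C(u,v)=0$ if $uv\equiv0$ on $C$, and otherwise $h_C(u,v)$ is the number of poles of $u/v$. Poles are always counted with multiplicity.

The next statement is the classical rational root test.

\begin{Observation}\label{obs:root}
Let $\theta_0,\dots,\theta_m$ be sections, not all zero, of a line bundle $\cS$ on $C$. A rational function $y$ on $C$ that satisfies $\sum_k\theta_k\,y^k=0$ has at most $\deg\cS$ poles.
\end{Observation}

\begin{proof}
We may assume that $\theta_m\neq0$. At a pole of $y$ of order $\nu$, the section $\theta_m=-\sum_{k<m}\theta_k\,y^{k-m}$ vanishes to order at least $\nu$.
\end{proof}

Now let $\cA$ and $\cM$ be very ample line bundles on $\bP$. Fix sections:
\[
u,v,w\in\HH(\bP,\cM),\qquad b\in\HH(\bP,\cA),\qquad\text{with}\quad\{b=0\}\subset\{w=0\}\ \text{ as sets}.
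\]
We allow $w=0$. Fix also integers $q\geqslant1$ and $n\geqslant(2N-1)\,q$. Our hypersurface is defined by:
\begin{equation}\label{eq:F}
F:=b\,w^n+\sum_{k=0}^{2N-1}a_k\,u^{qk}\,v^{n-qk}\ \in\ \HH(\bP,\cA\otimes\cM^n),
\end{equation}
where the coefficients $a_k\in\HH(\bP,\cA)$ are still to be chosen.

For two sections $f,g$ of a line bundle $\cS$, the Wronskian $[f,g]:=f\,\dd g-g\,\dd f$ is a global section of $\Omega_{\bP}\otimes\cS^2$. We can therefore define:
\begin{equation}\label{eq:theta}
\theta_k:=uvw\,[b,a_k]+a_k\,b\,\Big(qk\,v\,[w,u]+(n-qk)\,u\,[w,v]\Big)\ \in\ \HH(\bP,\Omega_{\bP}\otimes\cA^2\otimes\cM^3).
\end{equation}
On the open set $U:=\{uvw\neq0\}$, the section $b$ does not vanish, and:
\[
\frac{F}{b\,w^n}=1+\sum_{k=0}^{2N-1}\frac{a_k}{b}\,\Big(\frac uw\Big)^{qk}\Big(\frac vw\Big)^{n-qk}.
\]
Differentiating this function, with $\dd(g/f)=[f,g]/f^2$, we obtain:
\begin{equation}\label{eq:dF}
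\dd\Big(\frac{F}{b\,w^n}\Big)=\frac{v^n}{b^2\,uv\,w^{n+1}}\ \sum_{k=0}^{2N-1}\theta_k\,y^k,
\qquad\text{where}\quad y:=\Big(\frac uv\Big)^q.
\end{equation}

\begin{Proposition}\label{prop:coefficients}
For generic $a_0,\dots,a_{2N-1}\in\HH(\bP,\cA)$, the $a_k$ have no common zero in $\bP$, and the $\theta_k$ have no common zero in $\pi^{-1}(U)\subset\PO$.
\end{Proposition}

The proof is in Subsection~\ref{sub:coefficients}. We fix such coefficients, and come to the main estimate.

\begin{Proposition}\label{prop:upper}
Every curve in $\{F=\dd F=0\}\subset\PO$ satisfies:
\[
q\cdot h_C(u,v,w)\ \leqslant\ \tau_C+3\deg_C(\cA\otimes\cM).
\]
If $w=0$, this holds for every curve in $\{F=0\}\subset\PO$.
\end{Proposition}

\begin{proof}
{\em Step 1.} We show that:
\begin{equation}\label{eq:pencil}
q\cdot h_C(u,v)\ \leqslant\ \tau_C+2\deg_C\cA+3\deg_C\cM.
\end{equation}
By~\eqref{eq:gg}, the right-hand side is at least $\deg_C\cA\geqslant0$. So we may assume that $uv\not\equiv0$ on $C$. The left-hand side is then the number of poles of $y=(u/v)^q$.

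If $w\equiv0$ on $C$, the equation $F=0$ reads $\sum_k a_k\,y^k=0$. The $a_k$ are not all zero on $C$, so $y$ has at most $\deg_C\cA$ poles by Observation~\ref{obs:root}.

If $w\not\equiv0$ on $C$, then $C$ meets $\pi^{-1}(U)$, so the $\theta_k$ are not all zero on $C$. The equations $F=\dd F=0$ and~\eqref{eq:dF} give $\sum_k\theta_k\,y^k=0$ on $C$. The $\theta_k$ are sections of $\cO(1)\otimes\pi^*(\cA^2\otimes\cM^3)$, so Observation~\ref{obs:root} gives~\eqref{eq:pencil}. This is the only place where $\dd F=0$ is used.

\smallskip\noindent
{\em Step 2.} We show that:
\begin{equation}\label{eq:net}
n\,\big(h_C(u,v,w)-h_C(u,v)\big)\ \leqslant\ \deg_C\cA.
\end{equation}
If $w\equiv0$ on $C$, the two heights are equal. Otherwise $b\,w^n\not\equiv0$ on $C$, and since $F=0$, the sections $u,v$ are not both zero on $C$. Put $D:=\min(\dv u,\dv v)$. Every term of the sum in~\eqref{eq:F} vanishes along $nD$, so $\dv b+n\dv w\geqslant nD$. Therefore:
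\[
n\,\big(D-\min(D,\dv w)\big)=\max\big(0,\ nD-n\dv w\big)\ \leqslant\ \dv b.
\]
Taking degrees gives~\eqref{eq:net}.

\smallskip
Since $q\leqslant n$, the inequalities~\eqref{eq:pencil} and~\eqref{eq:net} together prove the proposition.
\end{proof}

\section{\bf Nets and Pencils Bound the Degree}\label{sec:nets}

In this section, $2c+r=N$. For $i=1,\dots,c+r$, let $\cM_i=\cB_i^N$ be the $N$-th power of a very ample line bundle $\cB_i$. For $i\leqslant c$, fix sections $w_i\in\HH(\bP,\cM_i)$ that {\sl meet properly}, in the sense that any $k$ of them have a common zero set of dimension at most $N-k$. For $i>c$, put $w_i:=0$.

A choice of sections $u_i,v_i\in\HH(\bP,\cM_i)$ then gives $c$ nets and $r$ pencils $(u_i,v_i,w_i)$. Their targets are the plane $T_i:=\PP^2$ for $i\leqslant c$, and the line $T_i:=\{[\alpha:\beta:0]\}\subset\PP^2$ for $i>c$. The product $T:=\prod_iT_i$ has dimension $2c+r=N$. Consider the closed set:
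\[
\Gamma:=\big\{(t,p)\in T\times\bP\ \colon\ (u_i,v_i,w_i)(p)\wedge t_i=0\ \text{ for all } i\big\}.
\]
The $i$-th condition says that $p$ is either a base point of the $i$-th system or is sent by it to $t_i$.

\begin{Proposition}\label{prop:finite}
For generic sections $u_i,v_i$, the projection $\Gamma\to T$ is finite.
\end{Proposition}

The proof is in Subsection~\ref{sub:finite}. We fix such sections.

\begin{Proposition}\label{prop:lower}
For any ample line bundle $\cH$ on $\bP$, there is an integer $\mu\geqslant1$ such that every curve in $\bP$ satisfies:
\begin{equation}\label{eq:lower}
\deg_C\cH\ \leqslant\ \mu\sum_{i=1}^{c+r}h_C(u_i,v_i,w_i).
\end{equation}
\end{Proposition}

\begin{proof}
Since $\Gamma\to T$ is finite, $\cO_T(1,\dots,1)$ is ample on $\Gamma$. So $\cO_T(\mu,\dots,\mu)\boxtimes\cH^{-1}$ is nef on $\Gamma$ for some $\mu\geqslant1$.

Given a curve $\gamma\colon C\to\bP$, let $t_i\colon C\to T_i$ be the morphism extending $[u_i:v_i:w_i]$, or any constant map if the three sections vanish identically on $C$. In both cases $\deg t_i^*\cO_{T_i}(1)=h_C(u_i,v_i,w_i)$. Now $(t_1,\dots,t_{c+r},\gamma)$ is a curve in $\Gamma$, and the nef bundle has nonnegative degree on it.
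\end{proof}

\section{\bf Applications to Ampleness}\label{sec:applications}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:proof}
By Observation~\ref{obs:criterion}, we need sections $F_i$ of $\cL_i^{d_i}$ for which every curve in $Z$ satisfies~\eqref{eq:goal}. Forgetting an equation only enlarges $Z$. We can lower $2c+r$ by one by forgetting $F_{c+r}=0$ if $r>0$, or $\dd F_c=0$ if $r=0$. So we may assume that $2c+r=N$.

\smallskip\noindent
{\em Step 1: the nets and pencils.}
Choose an ample $\cH$ such that all $\cH\otimes\cL_i^{-1}$ are nef, for instance $\cH=\bigotimes_i\cL_i$. Choose $s\geqslant0$ such that, for every $i$, the bundle $\cL_i^s$ is globally generated and $\cL_i^k$ is very ample for all $k>s$. If the $\cL_i$ are very ample, $s=0$ will do. Put:
\[
e:=(2s+1)\,N,\qquad \cM_i:=\cL_i^e=(\cL_i^{2s+1})^N.
\]
For $i\leqslant c$, take generic $z_i\in\HH(\bP,\cL_i^s)$ and $z_i'\in\HH(\bP,\cL_i^{s+1})$, and put $w_i:=(z_iz_i')^N$. These sections meet properly, because the linear systems are base point free. For $i>c$, put $w_i:=0$. Section~\ref{sec:nets} now provides sections $u_i,v_i$ and an integer $\mu$ satisfying~\eqref{eq:lower}. Set:
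\begin{equation}\label{eq:d}
q:=\mu N\,(3s^2+6e+1),\qquad \mathtt d:=(2N-1)\,e\,q+s^2+1.
\end{equation}

\smallskip\noindent
{\em Step 2: the hypersurfaces.}
Given $d_i\geqslant\mathtt d$, Euclidean division by $e$ gives:
\[
d_i=\epsilon_i+e\,n_i,\qquad s^2<\epsilon_i\leqslant s^2+e,\qquad n_i\geqslant(2N-1)\,q.
\]
Both $\cA_i:=\cL_i^{\epsilon_i}$ and $\cL_i^{d_i}=\cA_i\otimes\cM_i^{n_i}$ are very ample. Since $\epsilon_i>s^2$, we can write $\epsilon_i=\lambda_i\,s+\lambda_i'\,(s+1)$ with integers $\lambda_i,\lambda_i'\geqslant0$; for $s>0$, take for $\lambda_i'$ the remainder of $\epsilon_i$ modulo $s$. Define $b_i\in\HH(\bP,\cA_i)$ by $b_i:=z_i^{\lambda_i}(z_i')^{\lambda_i'}$ for $i\leqslant c$, and $b_i:=0$ for $i>c$. Then $\{b_i=0\}\subset\{w_i=0\}$.

Let $F_i\in\HH(\bP,\cL_i^{d_i})$ be the section~\eqref{eq:F} built from $u_i,v_i,w_i,b_i,q,n_i$, with generic coefficients.

\smallskip\noindent
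{\em Step 3: the inequality.}
Let $C$ be a curve in $Z$, and put $\ell:=\deg_C\cH$. Then $\deg_C(\cA_i\otimes\cM_i)\leqslant(s^2+2e)\,\ell$. Proposition~\ref{prop:upper} applies to every $i$, since $\dd F_i=0$ on $Z$ for $i\leqslant c$, and $w_i=0$ for $i>c$. It gives:
\[
0\ \leqslant\ q\cdot h_C(u_i,v_i,w_i)\ \leqslant\ \tau_C+(3s^2+6e)\,\ell.
\]
Summing over the $c+r\leqslant N$ indices and using~\eqref{eq:lower}, we get:
\[
q\,\ell\ \leqslant\ \mu N\,\big(\tau_C+(3s^2+6e)\,\ell\big).
\]
By the choice of $q$, this says that $\tau_C\geqslant\ell$, which is~\eqref{eq:goal}.\qed

\subsection{An effective value of $\mu$}
The only constant in~\eqref{eq:d} that is not yet explicit is $\mu$. B\'ezout's theorem bounds it; this plays the part of the effective Nakamaye theorem in~\cite{Deng}.

\begin{Proposition}\label{prop:mu}
In Step~1 above, one can take $\mu=e^{N-1}\,c_1(\cH)^N$.
\end{Proposition}

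\begin{proof}
Let $\gamma\colon C\to\bP$ be a curve, and let $t=(t_i)\colon C\to T$ be as in the proof of Proposition~\ref{prop:lower}. Put $\nu_i:=\dim T_i$ and $h_i:=h_C(u_i,v_i,w_i)$. The vector bundle $\cQ_i:=\cO_C^{\oplus(\nu_i+1)}/\,t_i^*\cO_{T_i}(-1)$ has rank $\nu_i$ and degree $h_i$. The triples $(u_i,v_i,w_i)$ for $i\leqslant c$ and the pairs $(u_i,v_i)$ for $i>c$ define a section of the rank $N$ bundle:
\[
\cE:=\bigoplus_i\ \cQ_i\boxtimes\cM_i\qquad\text{on }C\times\bP.
\]
Its zero set is $\{(x,p)\colon(t(x),p)\in\Gamma\}$. This set contains the graph of $\gamma$ and is finite over $C$, so it has the expected dimension one. Hence $c_N(\cE)$ is represented by a sum of its components with positive integer multiplicities~\cite[Proposition~14.1]{Fulton}.

Let $H$ and $L_i$ denote the classes of $\cH$ and $\cL_i$, and let $\phi$ be the class of a fibre $\{x\}\times\bP$. Since $H$ is nef on $C\times\bP$:
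\[
\deg_C\cH\ \leqslant\ H\cdot c_N(\cE)\ =\ H\cdot\prod_i\Big((eL_i)^{\nu_i}+h_i\,\phi\,(eL_i)^{\nu_i-1}\Big).
\]
Only the terms linear in $\phi$ survive, so the right-hand side equals:
\[
e^{N-1}\sum_i h_i\,\Big(H\cdot L_i^{\nu_i-1}\prod_{j\neq i}L_j^{\nu_j}\Big),
\]
with intersection numbers now taken on $\bP$. Each of these is at most $H^N$, because all $L_j$ and $H-L_j$ are nef.
\end{proof}

\subsection{The lower degree bound of Theorem~\ref{thm:one}}
Here all $\cL_i=\cL$, so we take $\cH=\cL$, $s=0$ and $e=N$. Choose $N+1$ sections of $\cL$ without common zero. They define a morphism $\rho\colon\bP\to\PP^N$ with $\rho^*\cO_{\PP^N}(1)=\cL$.

Perform Step~1 on $\PP^N$, where Proposition~\ref{prop:mu} gives $\mu=N^{N-1}$, and pull all the sections back by $\rho$. A curve in $\bP$ has the same degree and the same heights as its composite with $\rho$, so~\eqref{eq:lower} holds on $\bP$ with this $\mu$. Steps~2 and~3 use only~\eqref{eq:lower} and the shape of the $w_i$. They therefore apply, with:
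\[
\mathtt d=(2N-1)(6N+1)\,N^{N+1}+1\ \leqslant\ 12\,N^{N+3}.
\]

For $N\geqslant3$, we have $12\,N^{N+3}<N^{N+6}\leqslant N^{N^2}$, and the proof is complete. For $N\leqslant2$, the scheme $X$ is finite or empty, and there is nothing to prove, unless $(N,c,r)=(2,1,0)$. In that case $X$ is a smooth connected curve. If $g\geqslant0$ is the genus of a smooth member of $|\cL|$, adjunction gives:
\[
\deg\Omega_X=d_1\,\big(2g-2+(d_1-1)\,c_1(\cL)^2\big),
\]
which is positive as soon as $d_1\geqslant4$.\qed

\section{\bf Two Technical Details}\label{sec:details}

\subsection{Coefficients without common zeros}\label{sub:coefficients}

\begin{proof}[Proof of Proposition~\ref{prop:coefficients}]
Fix a point $(p,[\xi])\in\pi^{-1}(U)$. By~\eqref{eq:theta}, the value of $\theta_k$ at this point is a linear function of $a_k$ alone. This function is nonzero. Indeed, $\cA$ is very ample, so there is a section $a_k$ with $a_k(p)=0$ and $\dd a_k(\xi)\neq0$, and for it:
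\[
\theta_k(p,\xi)=(uvwb)(p)\cdot\dd a_k(\xi)\neq0.
\]
So the vanishing of all the $\theta_k$ at $(p,[\xi])$ imposes $2N$ independent linear conditions on $(a_0,\dots,a_{2N-1})$. Since $\dim\PO=2N-1$, for generic coefficients it happens at no point of $\pi^{-1}(U)$.

In the same way, the vanishing of all the $a_k$ at a point of $\bP$ imposes $2N>\dim\bP$ conditions.
\end{proof}

\subsection{Finiteness of the fibres}\label{sub:finite}
We cut by one hypersurface at a time. This kind of count is standard; compare~\cite{Benoist} and its use in~\cite{BD}.

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Let $E:=\bigoplus_i\HH(\bP,\cM_i)^{\oplus2}$ be the space of all choices of the $u_i,v_i$. The projection $\Gamma\to T$ is proper, so we only need its fibres $\Gamma_t\subset\bP$ to be finite. By semicontinuity of fibre dimension, the locus in $T\times E$ where $\Gamma_t$ is infinite is closed. Since $\dim T=N$, it suffices to show that, for each fixed $t$, this locus has codimension at least $N+1$ in $E$.

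The set $\Gamma_t$ is defined by the following $2c+r=N$ equations:
\[
\begin{array}{ll}
u_i-\alpha\,w_i=0,\quad v_i-\beta\,w_i=0\qquad&\text{if } i\leqslant c \text{ and } t_i=[\alpha:\beta:1],\\[3pt]
w_i=0,\quad \beta\,u_i-\alpha\,v_i=0&\text{if } i\leqslant c \text{ and } t_i=[\alpha:\beta:0],\\[3pt]
\beta\,u_i-\alpha\,v_i=0&\text{if } i>c \text{ and } t_i=[\alpha:\beta:0].
\end{array}
\]
Suppose that $k$ of them have the form $w_i=0$. They cut out a fixed set $Y_0$ of dimension at most $N-k$. Call the left-hand sides of the others $g_1,\dots,g_{N-k}$. Each $g_j$ is a section of some $\cM_i$, and the map from $E$ to the space of all such tuples $(g_j)$ is affine and surjective. We may therefore compute the codimension in the latter space.

Put $Y_j:=Y_0\cap\{g_1=\dots=g_j=0\}$. If $\Gamma_t=Y_{N-k}$ is infinite, there is a least $j\geqslant1$ with $\dim Y_j>N-k-j$. Then $g_j$ vanishes on an irreducible component $Y$ of $Y_{j-1}$ of dimension $N-k-j+1\geqslant1$. For given $g_1,\dots,g_{j-1}$, there are finitely many such components. So it remains to check that vanishing on $Y$ imposes at least $N+1$ linear conditions on a section of $\cM_i=\cB_i^N$.

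Since $\cB_i$ is very ample, it has two sections $\zeta,\zeta'$ whose ratio is a nonconstant rational function on $Y$, hence transcendental over $\KK$. The $N+1$ sections $\zeta^m(\zeta')^{N-m}$, for $0\leqslant m\leqslant N$, are then linearly independent on $Y$, as required.
\end{proof}

\end{document}
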